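# Mixing for the stochastic nonlinear Schrödinger equation on $\mathbb R^d$ with arbitrary damping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the damped nonlinear Schrödinger equation on $\mathbb R^d$ with additive white-in-time noise and an arbitrary damping coefficient $\lambda>0$. We treat every dimension, every energy-subcritical defocusing power and every mass-subcritical focusing power. If enough modes are forced, the invariant measure is unique and attracts all finite-energy data at a stretched-exponential rate. For a natural class of nondegenerate noises the rate is exponential. For polynomial nonlinearities, a single real Brownian motion suffices for uniqueness and mixing, provided its spatial profile is analytic and has no Euclidean symmetry.

## 1. Introduction

Consider
$$du=\big(i\Delta u-\lambda u+i\alpha|u|^{2\sigma}u\big)\,dt+\Phi\,dW,\qquad x\in\mathbb R^d.\tag{1}$$
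Here $W$ is a cylindrical Wiener process on a real separable Hilbert space $U$, and $\Phi:U\to H^1(\mathbb R^d;\mathbb C)$ is Hilbert–Schmidt. Throughout, $d\ge1$, $\lambda>0$, $\sigma>0$, and
$$d\sigma<2\ \text{ if }\alpha=1\text{ (focusing)},\qquad (d-2)\sigma<2\ \text{ if }\alpha=-1\text{ (defocusing)}.\tag{2}$$
Up to complex conjugation, this is the equation of Brzeźniak, Ferrario and Zanella [BFZ]. It is globally well posed in $H^1$ [dBD]. We write $P_t$ for its Markov semigroup.

### Previous results

Invariant measures exist for every $\lambda>0$ [Kim, EKZ]. The following was known about uniqueness on $\mathbb R^d$.

- For **large** $\lambda$ and $d\le3$, uniqueness was proved in [BFZ], with $\sigma<(1+\sqrt{17})/4$ if $d=3$. Nguyen and Seong [NS] extended this to $\sigma<3/2$ and obtained polynomial mixing, again for large $\lambda$. These results need no nondegeneracy of the noise.
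- For **arbitrary** $\lambda$, Nersesyan and Pan [NP] treated the defocusing cubic equation on the line, with sufficiently many forced modes. They proved uniqueness among measures concentrated on $H^2$, and polynomial mixing for $H^2$ data. They leave open uniqueness among all measures on $H^1$, and note that exponential mixing is open even on the torus.

On compact domains, polynomial mixing for arbitrary $\lambda$ is due to Debussche and Odasso [DO] on an interval, and to Liu, Lu and Shi [LLS] for the cubic equation on $\mathbb T^3$. The latter paper allows as few as three Brownian motions. Exponential mixing is known on the circle for bounded noise; see [CXZ] and its references.

### Results

All function spaces are regarded as real vector spaces. Let $H$ be $L^2$ or $H^1$, and let $\vartheta\in(0,1]$. We say that (1) is **$\vartheta$-mixing in $H$** if it has exactly one invariant Borel probability measure $\mu$ on $H^1$, and there are $C,c>0$ such that
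$$\Big|P_tf(u_0)-\int f\,d\mu\Big|\le C(1+\|u_0\|_{H^1})\,e^{-ct^\vartheta}\tag{3}$$
for all $u_0\in H^1$, $t\ge0$, and $f$ with $|f(u)-f(v)|\le1\wedge\|u-v\|_H$.

A *weight* is a radial, nondecreasing, 1-Lipschitz function $\rho\ge1$ tending to infinity. Let $\Sigma$ be the space with norm $\|u\|_\Sigma^2=\|u\|_{H^1}^2+\|\rho u\|_{L^2}^2$. Every $\Phi$ as above is Hilbert–Schmidt into $\Sigma$ for some weight, because every integrable function remains integrable after multiplication by the square of some weight. We sometimes assume a little more:

**(R)** For some $a\in(0,1]$, the operators $\Phi:U\to H^{1+a}$ and $\langle x\rangle^a\Phi:U\to L^2$ are Hilbert–Schmidt.

**Theorem A (every damping, dimension and power).** Fix a weight, a number $B$, and a sequence $(e_j)$ with dense real span in $L^2$. There is an integer $N_0$, depending only on these data and on $d,\sigma,\lambda$, with the following property. If $\|\Phi\|_{HS(U,\Sigma)}\le B$ and the $L^2$-closure of $\operatorname{Ran}\Phi$ contains $e_1,\dots,e_{N_0}$, then (1) is $\vartheta$-mixing in $L^2$ for some $\vartheta>0$. Under (R), it is also $\vartheta$-mixing in $H^1$.

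In particular, if $\operatorname{Ran}\Phi$ is dense in $L^2$, the invariant measure is unique for every $\lambda>0$.

**Theorem B (exponential mixing).** Assume (R), and suppose that $\operatorname{Ran}\Phi$ contains the Schwartz class $\mathcal S$. Then, for every $\lambda>0$, equation (1) is exponentially mixing ($\vartheta=1$) in $H^1$.

An example is $U=L^2$ and $\Phi=(1+|x|^2-\Delta)^{-k}$ with $k\ge d+1$.

**Theorem C (one Brownian motion).** Let $\sigma$ be an integer, so that $d\le3$ by (2). Let $\varphi\in\mathcal S$ be real-valued and real-analytic, and suppose that the only isometry of $\mathbb R^d$ preserving $\varphi^2$ is the identity. Let $\Phi\,dW=\varphi(x)\,d\beta$, where $\beta$ is one real Brownian motion. Then, for every $\lambda>0$, equation (1) is $\vartheta$-mixing in $H^1$ for some $\vartheta>0$.

This includes the defocusing cubic equation on $\mathbb R^3$. An admissible profile is
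$$\varphi(x)=(1+x_1+\dots+x_d)\exp\Big(-\sum_j jx_j^2\Big).$$
Indeed, a symmetry of $\varphi^2$ must preserve the quadratic form, so it can only change signs of coordinates. The linear factor excludes this.

The symmetry hypothesis is necessary for the hypoellipticity statement behind Theorem C (Proposition 14). If $\varphi^2\circ g=\varphi^2$, then $\varphi\circ g=\pm\varphi$ by analyticity, and the subspace $\{u:u\circ g=\pm u\}$ is invariant. We do not decide whether uniqueness can fail for such noises, nor whether $\vartheta=1$ is possible in Theorems A and C.

### Method

By local smoothing, the linearized flow is a strict contraction plus a compact operator. A quantitative form of this fact allows a feedback control whose frequency range grows as two solutions approach each other. This gives Theorem B using only polynomial moments of the energy.

For Theorems A and C we cancel the compact part by shifting the noise. This strategy comes from [KNS, CXZ, LL], and Section 6 is close in spirit to the polynomial mixing criterion of [LLS]. We give a self-contained version that yields a stretched-exponential rate and needs compactness and regularity only for the solution starting at zero.

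Theorem C uses Lie brackets, as in [HM]. With one profile, the usual brackets of the nonlinearity produce only functions of $\varphi$. The new step is to generate the local gauge rotations and bracket them with the Laplacian.

## 2. Deterministic estimates

Write $\|\cdot\|$ for the $L^2$ norm, $\|\cdot\|_p$ for the $L^p$ norm, and $\langle u,v\rangle=\operatorname{Re}\int u\bar v$. The constants $C,c>0$ and $b\ge1$ may change from line to line. Put
$$A=i\Delta-\lambda,\quad F(u)=i\alpha|u|^{2\sigma}u,\quad \gamma=e^{-\lambda/2},\quad r=2\sigma+2,\quad q=\frac{2r}{d\sigma},\quad p=\frac r{2\sigma}.$$
The pair $(q,r)$ is Strichartz admissible, and $q>2$ by (2). Fix another admissible pair $(q_1,r_1)$ with $r<r_1<\infty$. By Hölder's inequality and $H^1\subset L^{r_1}$, for every measurable set $E$,
$$\|1_Eu\|_r\le C\|1_Eu\|^{c}\|u\|_{H^1}^{1-c}.\tag{4}$$

On the time interval $[0,1]$ define
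$$\mathcal X=C_tL^2\cap L^q_tL^r,\qquad \mathcal Z=C_tH^1\cap L^q_tW^{1,r},\qquad \mathcal V=L^\infty_tL^p.$$
Elements of $\mathcal V$ take values in the real-linear maps of $\mathbb C$. The map $u\mapsto F'(u)$ is continuous from $C_tL^r$ to $\mathcal V$, and $\|F'(u)\|_p\le C\|u\|_r^{2\sigma}$. By (4), for $L\ge1$,
$$\|1_{|x|>L}F'(u)\|_p\le C\rho(L)^{-c}\|u\|_\Sigma^{2\sigma}.\tag{5}$$

Let $\mathcal Dg(t)=\int_0^te^{(t-s)A}g(s)\,ds$. The Strichartz estimates [Caz] say that $e^{tA}:L^2\to\mathcal X$ and $\mathcal D:L^{q'}_tL^{r'}+L^1_tL^2\to\mathcal X$ are bounded. All estimates in this section also hold on $[0,T]$ for $T\le1$.

**Lemma 1.** For $V\in\mathcal V$, the operator $R_V=(1-\mathcal DV)^{-1}$ exists on $\mathcal X$, depends norm-continuously on $V$, and satisfies $\|R_V\|\le\exp(C(1+\|V\|_{\mathcal V})^b)$.

*Proof.* For an interval $I$,
$$\|\mathcal D(1_IVw)\|_{\mathcal X}\le C|I|^{1-2/q}\|V\|_{\mathcal V}\|w\|_{L^q(I;L^r)}.$$
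Cut $[0,1]$ into at most $C(1+\|V\|_{\mathcal V})^{q/(q-2)}$ intervals $I_j$ on which the coefficient is at most $1/2$. Solve $w=w^0+\mathcal D(Vw)$ on them successively. The numbers $a_j=\|w\|_{L^q(I_j;L^r)}$ satisfy $a_j\le\|w^0\|_{\mathcal X}+\frac12\sum_{i\le j}a_i$, so $a_j\le2^j\|w^0\|_{\mathcal X}$. Continuity in $V$ follows from continuity of operator inversion. ∎

Fix a smooth radial $\chi$ with $1_{|x|\le1}\le\chi\le1_{|x|\le2}$. For $L\ge1$ put
$$\chi_L=\chi(x/L),\qquad S_L=\chi(-i\nabla/L^2),\qquad \Pi_Lg=S_L(\chi_Lg).$$

**Lemma 2.** For $V\in\mathcal V$ and $w\in\mathcal X$,
$$\|\mathcal D(1-\Pi_L)(Vw)\|_{\mathcal X}+\|(1-S_L)\mathcal D(Vw)\|_{\mathcal X}\le C\big(L^{-c}\|V\|_{\mathcal V}+\|1_{|x|>L}V\|_{\mathcal V}\big)\|w\|_{\mathcal X}.$$
Moreover, $g\mapsto(\mathcal D\Pi_Lg)(1)$ is compact from $L^2_tL^{r'}$ to $L^2$.

*Proof.* The local smoothing estimate [KPV] states that
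$$\|e^{it\Delta}f\|_{L^2(\mathbb R\times\{|x|\le2L\})}\le CL^{1/2}\||\nabla|^{-1/2}f\|.$$
Hence $\chi_Le^{it\Delta}(1-S_L)$ has norm at most $CL^{-1/2}$ from $L^2$ to $L^2_tL^2$. By Strichartz it is uniformly bounded into $L^2_tL^{r_1}$. Its norm into $L^2_tL^r$ is therefore at most $CL^{-c}$. By duality,
$$\Big\|\int_0^1e^{-is\Delta}(1-S_L)\chi_Lg(s)\,ds\Big\|\le CL^{-c}\|g\|_{L^2_tL^{r'}}.$$
Strichartz and the Christ–Kiselev lemma [CK], which applies because $2<q$, give
$$\|\mathcal D(1-S_L)\chi_Lg\|_{\mathcal X}\le CL^{-c}\|g\|_{L^2_tL^{r'}}.$$
Apply this to $g=Vw$, and estimate the terms containing $(1-\chi_L)Vw$ by Strichartz. This proves the first assertion.

The Fourier transform of $(\mathcal D\Pi_Lg)(1)$ is supported in a fixed ball and has $C^1$ norm at most $C_L\|g\|_{L^2_tL^{r'}}$. Compactness follows from Arzelà–Ascoli. ∎

For $u_0\in H^1$ and $z\in\mathcal Z$ with $z(0)=0$, consider
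$$u=e^{tA}u_0+z+\mathcal DF(u).\tag{6}$$
Kato's contraction argument [Caz, §4.4; dBD], on a ball of $L^\infty_tH^1\cap L^q_tW^{1,r}$ with the metric of $\mathcal X$, gives a unique local solution in $\mathcal Z$. It continues as long as its $H^1$ norm stays bounded. If $u$ and $v$ have data $(u_0,z)$ and $(v_0,z')$, then
$$\nabla u=R_{F'(u)}\nabla(e^{tA}u_0+z),\qquad v-u=R_{V_{u,v}}\big(e^{tA}(v_0-u_0)+z'-z\big),\tag{7}$$
where $V_{u,v}=\int_0^1F'(u+\theta(v-u))\,d\theta$.

**Lemma 3.** Suppose $u$ solves (6) on $[0,1]$ and $\sup_t\|u\|_{H^1}+\|z\|_{\mathcal Z}+\|v_0\|_{H^1}\le R$. If $\delta=\|v_0-u_0\|+\|z'-z\|_{\mathcal Z}$ is small enough in terms of $R$, then $v$ exists on $[0,1]$ and
$$\sup_t\|v\|_{H^1}\le C_R,\qquad \sup_t\|v-u\|\le C_R\delta,\qquad \sup_t\|v-u\|_r\le C_R\delta^c.$$

*Proof.* As long as $\|v-u\|_r\le1$, Lemma 1 and (7) give the first two bounds, and (4) gives the third. For small $\delta$, a continuity argument extends them to $[0,1]$. ∎

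The stochastic convolution $z(t)=\int_0^te^{(t-s)A}\Phi\,dW$ belongs to $\mathcal Z$ almost surely [dBD]. Its law $\mathbf P$ is a centred Gaussian measure on a separable Banach space, so it charges every ball about zero. For each $u_0$, equation (6) has a solution on $[0,1]$ for $\mathbf P$-almost every $z$, namely the solution of (1). Successive unit intervals use independent copies of $z$.

## 3. Energy estimates and recurrence

Fix a weight and a number $B\ge\|\Phi\|_{HS(U,\Sigma)}$.

**Lemma 4.** There are functions $Y_0\ge1$ on $H^1$ and $Y_1\ge1$ on $\Sigma$ with
$$c\|u\|_{H^1}^c\le Y_0(u)\le C(1+\|u\|_{H^1}),\qquad c\|u\|_\Sigma^c\le Y_1(u)\le C(1+\|u\|_\Sigma),$$
such that, for $Y=Y_0$ or $Y_1$ and $u_0$ in the corresponding space,
$$Y(u(t))\le e^{-ct}Y(u_0)+\zeta\quad(0\le t\le1),\qquad \mathbb P(\zeta>s)\le Ce^{-cs^2}.$$
If $\Phi=0$, then $\zeta$ is a constant. The constants depend only on $d,\sigma,\lambda,B$, and they remain valid when $\rho$ is replaced by a truncation $\rho\wedge\rho(L)$.

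*Proof.* Let $\mathcal H=\frac12\|\nabla u\|^2-\frac\alpha r\|u\|_r^r$. Put $m=1$ if $\alpha=-1$, and $m=1+\frac{2\sigma}{2-d\sigma}$ if $\alpha=1$. In the second case, Gagliardo–Nirenberg gives $\|u\|_r^r\le\frac14\|\nabla u\|^2+C\|u\|^{2m}$. Thus, for a large constant $G$, the function
$$E=\mathcal H+G(1+\|u\|^2)^m$$
is at least 1 and is comparable to $1+\|\nabla u\|^2+\|u\|_r^r+\|u\|^{2m}$.

Use the Itô formulas for mass and energy [dBD]. The damping contributes
$$-\lambda\big(\|\nabla u\|^2-\alpha\|u\|_r^r\big)-2\lambda mG\|u\|^2(1+\|u\|^2)^{m-1}\le-cE+C.$$
The Itô corrections are at most $C(1+\|u\|_r^{2\sigma}+\|u\|^{2m-2})$, which is sublinear in $E$. The quadratic variation has density at most $C(1+\|\nabla u\|^2+\|u\|_r^{2r-2}+\|u\|^{4m-2})$. With $\nu=1/\max(r,2m)$, we obtain
$$dE\le(-cE+C)\,dt+dM,\qquad d\langle M\rangle\le CE^{2-2\nu}dt.\tag{8}$$

Since $|\nabla\rho|\le1$,
$$d\|\rho u\|^2\le\big(-2\lambda\|\rho u\|^2+4\|\rho u\|\|\nabla u\|+B^2\big)dt+2\langle\rho^2u,\Phi\,dW\rangle.$$
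To justify this, apply Itô's formula with truncated weights and pass to the limit. The limiting identity also shows that $u$ is continuous in $\Sigma$. Hence $E_1=E+c_1\|\rho u\|^2$ satisfies (8) when $c_1>0$ is small.

Set $Y_0=E^\nu$ and $Y_1=E_1^\nu$. By concavity, $dY\le(-cY+C)dt+dM'$ with $d\langle M'\rangle\le C\,dt$. Take $\zeta=C+\sup_{t\le1}|\int_0^te^{cs}dM'|$ and use the exponential martingale inequality. ∎

Iterating Lemma 4 bounds all moments of $Y(u(t))$ uniformly in time.

Call a sequence of events *negligible* if the $n$-th has probability at most $Ce^{-cn^\vartheta}$ for some $C,c,\vartheta>0$, uniformly over the initial data under consideration.

**Lemma 5.** (i) Let $X_k\ge0$ be $\mathcal F_{k+1}$-measurable. Suppose $\mathbb E(X_k\mid\mathcal F_k)\le m$ and $\mathbb P(X_k>s\mid\mathcal F_k)\le Ce^{-s^c}$, with $m>0$. Then the events $\{\sum_{k<n}X_k>2mn\}$ are negligible.

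(ii) For each $b\ge1$ there is $C_b=C_b(d,\sigma,\lambda,B)$ such that, for bounded $Y(u_0)$, the events
$$\Big\{\sum_{k<n}\ \sup_{[k,k+1]}Y(u)^b>C_bn\Big\}$$
are negligible.

*Proof.* For (i), truncate the $X_k$ at $n^{1/4}$ and apply the Azuma–Hoeffding inequality. The probability is at most $Cn\exp(-n^{c/4})+\exp(-m^2\sqrt n/2)$.

For (ii), Lemma 4 and Young's convolution inequality bound the sum by $C(Y(u_0)^b+\sum_{k<n}\zeta_k^b)$. Apply (i) to $\zeta_k^b$. ∎

Let $\mathcal B_\delta$ be the closed ball of radius $\delta$ about zero in $H^1$.

**Lemma 6.** Drive $u$ and $v$ by the same noise, and let $\theta$ be the first integer time at which both lie in $\mathcal B_\delta$. There are $c,C>0$, depending on $\delta$, such that $\mathbb Ee^{c\theta}\le C(Y_0(u_0)+Y_0(v_0))$.

*Proof.* We first show that for each $R$ there are $T\in\mathbb N$ and $\eta>0$ with the following property: if $Y_0(u_0)\le R$ and the first $T$ forcings have $\mathcal Z$-norm at most $\eta$, then $u(T)\in\mathcal B_\delta$.

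By (6) and Strichartz, there is $\eta_0>0$ such that
$$\sup_{[0,1]}\|u\|_r\le\eta_0\quad\Longrightarrow\quad\|u(1)\|_{H^1}\le\gamma\|u_0\|_{H^1}+C\|z\|_{\mathcal Z}.$$
The unforced solution $u^\circ$ is bounded in $H^1$ by Lemma 4, and $\|u^\circ(t)\|=e^{-\lambda t}\|u_0\|$. So $\|u^\circ(t)\|_r\le\eta_0/2$ after an integer time $T_0(R)$. For any $T>T_0$ and small enough $\eta$, Lemma 3 gives $\|u-u^\circ\|_r\le\eta_0/2$ on $[0,T]$. Then (7) bounds $\|u(T_0)\|_{H^1}$ independently of $T$, and $\|u(T)\|_{H^1}\le C_R\gamma^{T-T_0}+C\eta$. Choose $T$ large, then $\eta$ small.

Now put $y_n=Y_0(u(n))+Y_0(v(n))$. Lemma 4 gives $\mathbb Ey_T\le e^{-c}y_0+C_0$ for every $T\ge1$. Choose $R$ with $e^{-c}+C_0/R<1$, and take $T,\eta$ as above. From $\{y_0\le R\}$, the pair lies in $\mathcal B_\delta^2$ at time $T$ with probability at least $p_0=\mathbf P(\|z\|_{\mathcal Z}\le\eta)^T>0$.

Kill the $T$-step chain when it enters $\mathcal B_\delta^2$. Considering $y\le R$ and $y>R$ separately, we see that each step multiplies the expectation of $1+p_0y/(2C_0)$ by at most a fixed factor less than 1. This gives the exponential moment. ∎

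## 4. From coupling to mixing

A *coupling* is a process $(u_n,v_n)$, adapted to a filtration, such that each component is a Markov chain with kernel $P_1$ in that filtration.

We construct couplings by choosing, at each step, two forcings $z,z'$ with conditional law $\mathbf P$. We use the following standard fact [KS, §1.2]. If the law of $\tilde z$ is within $\eta$ of $\mathbf P$ in total variation, one can adjoin $z'\sim\mathbf P$ with $\mathbb P(z'\ne\tilde z)\le\eta$, measurably in any parameters.

**Proposition 7.** Let $\delta,\vartheta\in(0,1]$. Suppose that for every $v_0\in\mathcal B_\delta$ there are a coupling started at $(0,v_0)$ and a stopping time $\tau\in\{1,2,\dots,\infty\}$ such that, uniformly in $v_0$,
$$\|u_n-v_n\|\le e^{-cn}\text{ on }\{\tau>n\},\qquad \mathbb P(\tau<\infty)\le\tfrac18,\qquad \mathbb P(\tau=n)\le Ce^{-cn^\vartheta}.$$
Then (1) is $\vartheta$-mixing in $L^2$.

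*Proof.* Fix $f$ with $|f(u)-f(v)|\le1\wedge\|u-v\|$. For small $a>0$, put $\omega(n)=e^{an^\vartheta}$, which is submultiplicative, and
$$s_n=\max_{k\le n}\ \omega(k)\sup_{v\in\mathcal B_\delta}|P_kf(v)-P_kf(0)|<\infty.$$
For arbitrary $u,v\in H^1$, stop at the time $\theta$ of Lemma 6. The Markov property and Jensen's inequality give
$$\omega(n)|P_nf(u)-P_nf(v)|\le(1+2s_n)\,\mathbb E\omega(\theta)\le(1+2s_n)\big(C(Y_0(u)+Y_0(v))\big)^{a/c}.\tag{9}$$

Next, stop the given coupling at $\tau$ and apply (9) to $(u_\tau,v_\tau)$. For small $a$ this yields
$$s_n\le C+(1+2s_n)\sup_{v_0\in\mathcal B_\delta}\mathbb E\,Q^a,\qquad Q=1_{\tau<\infty}\,e^{\tau^\vartheta}\big(C(Y_0(u_\tau)+Y_0(v_\tau))\big)^{1/c}.$$
Sum over the values of $\tau$, using Cauchy–Schwarz and Lemma 4. This shows that $\mathbb EQ^{a_0}\le C$ for some $a_0>0$. By Hölder's inequality,
$$\mathbb EQ^a\le C^{a/a_0}\,8^{-(1-a/a_0)}\le\tfrac14$$
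for small $a$. Hence $\sup_ns_n\le C$. By (9), and the Markov property for non-integer times,
$$|P_tf(u)-P_tf(v)|\le C(Y_0(u)+Y_0(v))\,e^{-at^\vartheta}.\tag{10}$$

It follows that the laws $P_t(0,\cdot)$ are Cauchy in the bounded-Lipschitz metric of $L^2$. Their $H^1$ moments are bounded, so the limit $\mu$ has all $H^1$ moments. For $t\le1$, Lemma 3 shows that $P_tf$ is $L^2$-continuous on closed balls of $H^1$. With the moment bounds, this allows passage to the limit in $P_{s+t}f(0)=P_s(P_tf)(0)$ as $s\to\infty$. Thus $\mu$ is invariant.

Integrating (10) against $\mu$ gives (3). If $\mu'$ is any invariant probability on $H^1$, dominated convergence gives $\int f\,d\mu'=\lim_t\int P_tf\,d\mu'=\int f\,d\mu$. Since $H^1$ and $L^2$ induce the same Borel sets on $H^1$, we get $\mu'=\mu$. ∎

**Proposition 8.** Under (R), $\vartheta$-mixing in $L^2$ implies $\vartheta$-mixing in $H^1$.

*Proof.* Take $\rho=\langle x\rangle^a$. Fix $n$ and $1\le L\le e^{c_0n}$, with $c_0$ small. Apply Lemma 4 with the weight $\rho\wedge\rho(L)$, for which $Y_1(u_0)\le CL(1+\|u_0\|_{H^1})$. With this weight, put
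$$\Lambda_k=2+\sup_{[k,k+1]}\|u\|_\Sigma+\|z_k\|_{\mathcal Z},$$
where $z_k$ is the forcing on $[k,k+1]$. For $k\ge n/2$, every moment of $\Lambda_k$ is bounded by a power of $C(1+\|u_0\|_{H^1})$.

Restart (6) on subintervals of length $c\Lambda_k^{-b}$. On each of them, Strichartz bounds the $L^q_tL^r$ norm of $\nabla u$ by $C\Lambda_k$. Therefore $\|\nabla u(k+\cdot)\|_{\mathcal X}\le C\Lambda_k^b$. Lemma 2 and (5) now give
$$\|(1-S_L)\nabla u(k+1)\|\le e^{-\lambda}\|(1-S_L)\nabla u(k)\|+CL^{-c}\big(\Lambda_k^b+\|z_k(1)\|_{H^{1+a}}\big).$$
Iterating over $n/2\le k<n$, we obtain
$$\mathbb E\|(1-S_L)u(n)\|_{H^1}\le C(1+\|u_0\|_{H^1})^bL^{-c}.$$

If $|f(u)-f(v)|\le1\wedge\|u-v\|_{H^1}$, then $(CL^2)^{-1}f\circ S_L$ is an admissible observable in $L^2$. Hence
$$|P_nf(u_0)-P_nf(v_0)|\le C(1+\|u_0\|_{H^1}+\|v_0\|_{H^1})^b\big(L^2e^{-cn^\vartheta}+L^{-c}\big).$$
Take $L=e^{c'n^\vartheta}$ with $c'$ small, and integrate $v_0$ against $\mu$. The left side is at most 1, so taking a $b$-th root of the bound gives (3) at integer times. The Markov property gives all times. ∎

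## 5. Proof of Theorem B

Take $\rho=\langle x\rangle^a$. The theorem rests on the following one-step estimate.

**Lemma 9.** There are $\varepsilon,\delta_0,C,b>0$ with the following property. If $u_0\in\Sigma$, $v_0\in H^1$ and $\|u_0-v_0\|\le\delta\le\delta_0$, then there is a one-step coupling with
$$\mathbb P\big(\|u_1-v_1\|>\gamma\delta\big)\le C\delta^\varepsilon\big(Y_1(u_0)+Y_0(v_0)\big)^b.$$

*Proof.* By the closed graph theorem, the inverse $\Phi^{-1}:\mathcal S\to(\ker\Phi)^\perp$ is continuous. Each Schwartz seminorm of $\Pi_Lg$ is bounded by a constant times a power of $L$ times $\|g\|_{r'}$. Therefore, for some $k$,
$$\|\Phi^{-1}\Pi_Lg\|_U\le CL^k\|g\|_{r'}.$$
Put $L=\delta^{-1/(4k)}$ and $R=\delta^{-\varepsilon}$.

Let $u$ have data $(u_0,z)$, and solve
$$w=e^{tA}(v_0-u_0)+\mathcal D(1-\Pi_L)\big(F(u+w)-F(u)\big).$$
The local theory for (6) applies, because $\Pi_L$ is bounded on $L^{r'}$ and $W^{1,r'}$. The solution $w$ is adapted. Let $T$ be the first time at which $\|u\|_\Sigma\ge R$, or $\|u+w\|_{H^1}\ge R$, or $\|w\|\ge2\delta$, or $t=1$.

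Before $T$, the potential $V=V_{u,u+w}$ satisfies, by (4),
$$\|V\|_p\le CR^{2\sigma},\qquad \|1_{|x|>L}V\|_p\le C\big(\|1_{|x|>L}u\|_r+\|w\|_r\big)^{2\sigma}\le CR^{2\sigma}\delta^c.$$
Lemma 2 gives, on $[0,T]$,
$$\|w-e^{tA}(v_0-u_0)\|_{\mathcal X}\le CR^{2\sigma}\delta^c\|w\|_{\mathcal X},$$
where $c>0$ does not depend on $\varepsilon$. Fix $\varepsilon>0$ with $2\sigma\varepsilon<\min(c,\frac14)$ and $\varepsilon\le\frac12$. For small $\delta_0$ we get
$$\|w\|_{\mathcal X}\le C\delta,\qquad \|w(t)\|\le(e^{-\lambda t}+\gamma-e^{-\lambda})\delta<2\delta\quad(t\le T).\tag{11}$$

The adapted control $h=-1_{[0,T]}\Phi^{-1}\Pi_L(Vw)$ satisfies
$$\|h\|_{L^2(0,1;U)}\le CL^kR^{2\sigma}\delta\le\delta^{1/2}.$$
On $[0,T]$, the function $u+w$ solves (6) with data $(v_0,\tilde z)$, where $\tilde z=z+\mathcal D\Phi h$. By Girsanov's theorem and Pinsker's inequality, the law of $\tilde z$ is within $\delta^{1/2}$ of $\mathbf P$. Adjoin $z'\sim\mathbf P$ accordingly, and let $v$ have data $(v_0,z')$.

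Suppose that $z'=\tilde z$, $\sup_{[0,1]}\|u\|_\Sigma<R$ and $\sup_{[0,1]}\|v\|_{H^1}<R$. Then $v=u+w$ up to $T$, so $T=1$, and (11) gives $\|v(1)-u(1)\|\le\gamma\delta$. Lemma 4 and Markov's inequality bound the probability that one of these three conditions fails. ∎

Start from $(0,v_0)$ with $v_0\in\mathcal B_\delta$. Let $\tau$ be the first $n$ with $\|u_n-v_n\|>\gamma^n\delta$. At each step $n<\tau$, use Lemma 9 with $\gamma^n\delta$ in place of $\delta$. Afterwards use equal noises. Lemma 4 gives
$$\mathbb P(\tau=n+1)\le C(\gamma^n\delta)^\varepsilon.$$
For small $\delta$, Proposition 7 applies with $\vartheta=1$. Proposition 8 completes the proof of Theorem B. ∎

## 6. A criterion for degenerate noise, and Theorem A

For $V\in\mathcal V$ define
$$J_Vf=(R_Ve^{tA}f)(1),\qquad K_V=J_V-e^A,\qquad \mathcal A_Vh=(R_V\mathcal D\Phi h)(1),$$
where $f\in L^2$ and $h\in L^2(0,1;U)$. These operators depend norm-continuously on $V$.

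Call a solution $u$ on $[0,1]$ **correctable** if, for $V=F'(u)$, there is a bounded operator $\Theta:L^2\to L^2(0,1;U)$ with
$$\|J_V+\mathcal A_V\Theta\|<\gamma.$$

**Lemma 10.**

1. For each $R$, the set $\{K_{F'(u)}f:\|f\|\le1,\ \sup_t\|u\|_\Sigma\le R\}$ is precompact in $L^2$.
2. The closure of $\operatorname{Ran}\mathcal A_V$ contains $\operatorname{Ran}\Phi$.
3. Let $V=F'(u)$, and let $Q$ be the orthogonal projection onto that closure. If $K_V$ is compact and $\|(1-Q)K_V\|<\gamma-e^{-\lambda}$, then $u$ is correctable.

*Proof.* (1) We have $K_Vf=\mathcal D(Vw)(1)$, where $w=R_Ve^{tA}f$ is uniformly bounded in $\mathcal X$. By Lemma 2 and (5), the set is uniformly approximated, as $L\to\infty$, by the precompact sets $\{\mathcal D\Pi_L(Vw)(1)\}$.

(2) For $e\in U$ take $h=\eta^{-1}1_{[1-\eta,1]}e$. As $\eta\to0$, we have $(\mathcal D\Phi h)(1)\to\Phi e$ in $L^2$ and $\mathcal D\Phi h\to0$ in $L^q_tL^r$. Since $R_V=1+R_V\mathcal DV$, it follows that $\mathcal A_Vh\to\Phi e$.

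(3) By compactness, the strict inequality remains true for the projection $Q'$ onto some finite-dimensional subspace of $\operatorname{Ran}\mathcal A_V$. Choose $\Theta$ with $\mathcal A_V\Theta=-Q'K_V$, and use $\|e^A\|=e^{-\lambda}$. ∎

**Proposition 11.** There is $\varepsilon=\varepsilon(d,\sigma,\lambda,B)>0$ with the following property. Suppose that $\mathcal K$ is bounded in $H^1$ and compact in $L^2$, and that:

- **(a)** for each $u_0\in\mathcal K$, the solution is correctable with probability greater than $1-\varepsilon$;
- **(b)** for the solution starting at $0$, the events $\{\#\{k<n:u(k)\notin\mathcal K\}>\varepsilon n\}$ are negligible.

Then (1) is $\vartheta$-mixing in $L^2$ for some $\vartheta>0$.

*Proof.* **Step 1: choice of $\varepsilon$.** Consider any coupling of solutions started at $(0,v_0)$ with $v_0\in\mathcal B_1$. Put
$$d_k=\|u_k-v_k\|,\qquad \Xi_k=\sup_{[k,k+1]}\big(Y_0(u)+Y_0(v)\big).$$
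If step $k$ uses equal noises, Lemma 1 and (7) give
$$d_{k+1}\le\gamma\exp(C_1\Xi_k^b)\,d_k.\tag{12}$$
By Lemma 5, the events $\{\sum_{k<n}\Xi_k^{2b}>C_2n\}$ are negligible. The constants $b,C_1,C_2$ depend only on $d,\sigma,\lambda,B$, and not on the coupling. Choose $\varepsilon$, and then $R$, so that
$$C_1\sqrt{4\varepsilon C_2}\le\lambda/4,\qquad C_2R^{-2b}\le\varepsilon.$$

**Step 2: one step of the coupling.** We claim that there are $\delta_*\in(0,1]$ and $C_*$ such that, whenever
$$u_0\in\mathcal K,\qquad Y_0(v_0)\le R,\qquad d_0\le\delta_*,\tag{13}$$
there is a one-step coupling with three possible outcomes:

- a *contraction*, in which $d_1\le\gamma d_0$;
- an *idle step*, in which $z'=z$, of probability at most $\varepsilon$;
- an *accident*, of probability at most $C_*d_0$.

Since $\mathcal K$ is compact, it suffices to treat $u_0$ in an $L^2$-neighbourhood of a fixed $u_*\in\mathcal K$. By Lemma 3, the forcings for which the solution from $u_*$ exists and is correctable form an open set. By (a), this set contains a compact set $Z$ with $\mathbf P(Z)>1-\varepsilon$.

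Fix $z_*\in Z$, with its correcting operator $\Theta$. Let $u$ have data $(u_0,z)$, and let $v$ have data $(v_0,\ z+\mathcal D\Phi\Theta(v_0-u_0))$. Suppose that $z$ is close to $z_*$ and that $u_0,v_0$ are $L^2$-close to $u_*$. By Lemma 3 both solutions exist, and $V=V_{u,v}$ is close to the potential of the solution with data $(u_*,z_*)$. Then (7) gives
$$\|v(1)-u(1)\|=\|(J_V+\mathcal A_V\Theta)(v_0-u_0)\|\le\gamma d_0.$$

Cover $Z$ by finitely many such open balls of forcings, with operators $\Theta_1,\dots,\Theta_m$, and intersect the corresponding neighbourhoods of $u_*$. Choose Lipschitz functions $\psi_0,\dots,\psi_m\ge0$ of the forcing with sum 1, such that $\psi_0=0$ on $Z$ and, for $j\ge1$, $\psi_j=0$ outside the $j$-th ball.

Draw $z\sim\mathbf P$, and then draw an index $j$ with probability $\psi_j(z)$. Put $\tilde z=z+\mathcal D\Phi h_j$, where $h_0=0$ and $h_j=\Theta_j(v_0-u_0)$. For measurable $f$ with $|f|\le1$,
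$$\big|\mathbb E\,\psi_j(z)f(z+\mathcal D\Phi h_j)-\mathbb E\,\psi_j(z)f(z)\big|\le\operatorname{Lip}(\psi_j)\|\mathcal D\Phi h_j\|_{\mathcal Z}+\|h_j\|_{L^2(0,1;U)}.$$
To see this, first shift the argument of $\psi_j$, and then apply the Cameron–Martin theorem to $\psi_jf$. Summing over $j$ shows that the law of $\tilde z$ is within $C_*d_0$ of $\mathbf P$.

Adjoin $z'\sim\mathbf P$ accordingly, and declare an accident if $z'\ne\tilde z$. Otherwise the step is idle if $j=0$, and a contraction if $j\ge1$. This proves the claim.

**Step 3: iteration.** Start at $(0,v_0)$, with $v_0\in\mathcal B_\delta$ and $\delta\le\delta_*$. Use Step 2 when the current pair satisfies (13), and equal noises otherwise. Let $\tau$ be the first $n$ such that step $n-1$ is an accident or $d_n>\delta_*e^{-\lambda n/4}$.

By (b) and Lemma 5, outside a negligible event the following hold:

- $\sum_{k<n}\Xi_k^{2b}\le C_2n$, so $Y_0(v_k)>R$ for at most $\varepsilon n$ indices $k<n$;
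- $u_k\notin\mathcal K$ for at most $\varepsilon n$ indices $k<n$;
- Step 2 produces at most $2\varepsilon n$ idle steps before time $n$.

Suppose that these hold, that $\tau\ge n$, and that step $n-1$ is not an accident. Then all but at most $4\varepsilon n$ of the first $n$ steps are contractions. By (12) and Cauchy–Schwarz,
$$d_n\le d_0\,\gamma^n\exp\big(C_1\sqrt{4\varepsilon n}\sqrt{C_2n}\big)\le\delta_*e^{-\lambda n/4}.$$
So $\tau>n$. Consequently
$$\mathbb P(\tau=n)\le Ce^{-cn^\vartheta}+C_*\delta_*e^{-\lambda(n-1)/4},\tag{14}$$
uniformly in $\delta\le\delta_*$.

Now fix $n$ and $M$. Until an accident occurs or $\sum_{j<k}\Xi_j^b$ exceeds $M$, we have $d_k\le\delta e^{C_1M}$. Hence, for small $\delta$,
$$\mathbb P(\tau\le n)\le Cn/M+nC_*\delta e^{C_1M}.$$
Choose $n$ large using (14), then $M$ large, then $\delta$ small. This gives $\mathbb P(\tau<\infty)\le1/8$, and Proposition 7 applies. ∎

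**Proof of Theorem A.** Closed balls of $\Sigma$ are compact in $L^2$. By Lemma 5, a ball $\mathcal K$ whose radius depends only on $d,\sigma,\lambda,B$ satisfies (b). By Lemma 4, there is $R$, depending on the same data, such that $\sup_{[0,1]}\|u\|_\Sigma\le R$ with probability greater than $1-\varepsilon$ for every $u_0\in\mathcal K$.

Choose $N_0$ so that the precompact set in Lemma 10(1) lies within $(\gamma-e^{-\lambda})/2$ of $\operatorname{span}(e_1,\dots,e_{N_0})$. Parts (2) and (3) of that lemma give (a). Propositions 11 and 8 finish the proof. ∎

## 7. Proof of Theorem C

In this section $\sigma$ is an integer, $d\le3$, $\Phi\,dW=\varphi\,d\beta$ and $\rho=\langle x\rangle$. We verify the hypotheses of Proposition 11 for a large closed ball $\mathcal K$ of $\Sigma\cap H^4$.

### 7.1. Regularity, and condition (b)

The next lemma is a form of the asymptotic smoothing known for the deterministic equation [Gou].

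**Lemma 12.** If $u_0\in\Sigma\cap H^4$, then $u\in C([0,1];H^4)$ almost surely. Moreover, $Z(t)=1+\|\nabla^4u(t)\|$ satisfies
$$Z(1)\le\max\{\gamma Z(0),\exp(C\Lambda^b)\},\qquad \Lambda=2+\sup_{[0,1]}\|u\|_\Sigma+\sup_{[0,1]}\|z\|_{H^5}.$$

*Proof.* Let $G$ denote any quantity of the form $\exp(C\Lambda^b)$. Write $\nabla^4F(u)=F'(u)\nabla^4u+Q$. Each term of $Q$ is a product of $2\sigma+1$ factors, at least two of which are differentiated, with orders adding up to 4. For $1\le j\le3$, Gagliardo–Nirenberg gives
$$\|\nabla^ju\|_r\le C\|\nabla u\|^{1-\theta_j}\|\nabla^4u\|_r^{\theta_j},\qquad \theta_j=\frac{j-1+2/q}{3+2/q}.$$
In each term these exponents add up to at most $\theta=\frac{2+4/q}{3+2/q}<1$. Thus $\|Q\|_{L^{q'}_tL^{r'}}\le GD^\theta$, where $D=1+\|\nabla^4u\|_{\mathcal X}$.

Lemma 1 gives $D\le G(Z(0)+D^\theta)$, and hence $D\le GZ(0)$. The equation is locally well posed in the algebra $H^4$, and $D$ is finite on compact intervals of existence by Strichartz. The a priori bound therefore extends the $H^4$ solution to $[0,1]$.

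Split $\nabla^4u(1)$ using $S_L$ and $1-S_L$. Lemma 2 and (5) give
$$Z(1)\le e^{-\lambda}Z(0)+G\big(L^8+L^{-c}Z(0)+Z(0)^\theta\big).$$
Taking $L=Z(0)^{1/16}$ yields $Z(1)\le e^{-\lambda}Z(0)+GZ(0)^{\theta'}$ with $\theta'<1$. This implies the claim. ∎

Take $u_0=0$, and let $\Lambda_j$ be the value of $\Lambda$ on $[j,j+1]$. If $\log Z(k)>R>0$, iterating Lemma 12 produces $j<k$ with
$$C\Lambda_j^b-\tfrac\lambda2(k-1-j)>R.$$
Each $j$ accounts for at most $C'\Lambda_j^b$ values of $k$, and only when $C\Lambda_j^b>R$. Therefore
$$\#\{k<n:\log Z(k)>R\}\le C''R^{-1}\sum_{j<n}\Lambda_j^{2b}.$$
By Lemma 5 the sum is $O(n)$ outside a negligible event, and the $\Sigma$ norm is controlled in the same way. So (b) holds when $\mathcal K$ is large enough.

### 7.2. A geometric lemma

The following lemma is inspired by the correspondence between function algebras and equidistant foliations in [MR].

**Lemma 13.** Let $d\le3$. Let $s\in\mathcal S$ be real-valued, real-analytic, and preserved by no isometry except the identity. Let $\mathfrak A$ be the smallest real algebra, without unit, that contains $s$ and is closed under $\Gamma(f,g)=\nabla f\cdot\nabla g$. Put $E_x=\{\nabla f(x):f\in\mathfrak A\}$. Then
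$$\Omega=\{x:s(x)\ne0,\ E_x=\mathbb R^d\}$$
is an open set of full measure, and $\mathfrak A$ separates its points.

*Proof.* **Step 1: equivalent points.** We claim that $D^nf(\nabla m_1,\dots,\nabla m_n)\in\mathfrak A$ for all $f,m_j\in\mathfrak A$. This follows by induction and polarization from
$$D^{n+1}f(\nabla m,\dots,\nabla m)=\Gamma\big(m,D^nf(\nabla m,\dots,\nabla m)\big)-\tfrac n2D^nf\big(\nabla\Gamma(m,m),\nabla m,\dots,\nabla m\big).$$

Write $x\sim y$ if all functions in $\mathfrak A$ agree at $x$ and $y$. In that case $O_{xy}:\nabla m(x)\mapsto\nabla m(y)$ is a well-defined linear isometry of $E_x$ onto $E_y$. By the claim, the analytic functions $t\mapsto f(x+t\nabla m(x))$ and $t\mapsto f(y+t\nabla m(y))$ have the same Taylor series. Hence
$$x+e\sim y+O_{xy}e\qquad(e\in E_x).\tag{15}$$
If $E_x=\mathbb R^d$, then $x+e\mapsto y+O_{xy}e$ is an isometry preserving $s$, so $y=x$. This proves the separation property.

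Let $k=\max_x\dim E_x\ge1$ and $\Omega_k=\{x:s(x)\ne0,\ \dim E_x=k\}$. By analyticity, $\Omega_k$ is open and has full measure. It remains to exclude $k<d$.

**Step 2: if $k<d$, the classes lie on concentric spheres.** The set $\Omega_k$ is a union of equivalence classes. Each of these is compact, since $s$ vanishes at infinity. By maximality of $k$, each is locally a level set of $k$ functions with independent gradients. It is therefore a submanifold of dimension $d-k$, with normal spaces $E_x$.

Let $\mathcal F$ and $\mathcal G$ be two such classes. Suppose $(x,z)\in\mathcal F\times\mathcal G$ maximizes or minimizes $|x-z|$. Then $z-x\in E_x$. By (15), every point of $\mathcal F$ is at this same distance from some point of $\mathcal G$. So both the maximal and the minimal distance to $\mathcal G$ are constant on $\mathcal F$.

Fix $\mathcal G$. The function $x\mapsto\max_{z\in\mathcal G}|x-z|^2$ is strictly convex and coercive. Take its unique minimizer as the origin. This function is constant on classes in $\Omega_k$, so the classes $\mathcal G_n$ through points $x_n\in\Omega_k$ with $x_n\to0$ shrink to $\{0\}$. Consequently $|x|=\lim_n\operatorname{dist}(x,\mathcal G_n)$ is constant on each class in $\Omega_k$.

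If $k=1<d$, these classes are entire spheres. Then $s$ is radial, a contradiction.

**Step 3: the case $k=2$, $d=3$.** Let $x(t)$ be an arclength parametrization of a component of a class in $\Omega_2$. It is a closed curve on a sphere. Put $n=x/|x|$ and $\nu=n\times x'$. Then $E_{x(t)}=\operatorname{span}(n,\nu)$, and $\nu'=-\kappa(t)n'$ for a continuous scalar function $\kappa$.

Let $O_t=O_{x(0)x(t)}$, which depends continuously on $t$. For small $e\in E_{x(0)}$, (15) and Step 2 give $|x(0)+e|=|x(t)+O_te|$. Hence $O_tn(0)=n(t)$, and by continuity $O_t\nu(0)=\nu(t)$. So, for $f\in\mathfrak A$ and $\Psi=a\,n(t)+b\,\nu(t)$, the value $f(\Psi)=\tilde f(a,b)$ does not depend on $t$.

Since $\partial_t\Psi=(a-b\kappa)n'$, we have $\nabla f(\Psi)\perp n'$ when $a\ne b\kappa$, and by continuity for all $a,b$. Thus
$$\nabla f(\Psi)=\tilde f_a\,n+\tilde f_b\,\nu.$$
Differentiate in $t$ at a point where $a=b\kappa(t)$. This gives $\tilde f_a=\kappa(t)\tilde f_b$. So $b\tilde f_a-a\tilde f_b=0$ on the line $a=b\kappa(t)$.

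If $\kappa$ were not constant, these lines would cover an open set, and the identity would hold everywhere by analyticity. At $(a,b)=(|x|,0)$ it would make every gradient radial, contradicting $k=2$.

So $\kappa$ is constant. Then $\omega=\nu+\kappa n$ is a constant nonzero vector, and $n\cdot\omega=\kappa$. The curve is a circle about the axis $\mathbb R\omega$, and each map $t\mapsto\Psi$ traces an orbit of the rotations about this axis. The plane $E_{x(0)}$ contains the axis, so it meets every orbit. Hence $s$ is axisymmetric, a contradiction. ∎

### 7.3. Hypoellipticity, and condition (a)

**Proposition 14.** Let $u\in C([0,1];H^4)$ be a solution driven by a nowhere differentiable path $\beta$. Then $\mathcal A_{F'(u)}$ has dense range in $L^2$.

*Proof.* Put $X(u)=Au+F(u)$. Let $\xi_1$ be orthogonal to the range. Solve
$$-\dot\xi=X'(u)^*\xi,\qquad \xi(1)=\xi_1,$$
with $\xi\in C_tL^2\cap C^1_tH^{-2}$. This is possible because $F'(u)$ is a bounded multiplier. Since $\langle\xi_1,\mathcal A_{F'(u)}h\rangle=\int_0^1h(t)\langle\xi(t),\varphi\rangle\,dt$, we have $\langle\xi(t),\varphi\rangle=0$ for all $t$.

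Call a vector field $G$ *null* if $\langle\xi(t),G(u(t))\rangle=0$ for all $t$. Thus the constant field $\varphi$ is null. Call $G$ *admissible* if it is a continuous polynomial map both from $H^4$ to $H^2$ and from $H^2$ to $L^2$. Write
$$\partial G(u)=G'(u)\varphi,\qquad [X,G](u)=G'(u)X(u)-X'(u)G(u).$$

**Step 1: if $G$ is admissible and null, then $\partial G$ and $[X,G]$ are null.**

The function $v=u-\beta\varphi$ lies in $C_tH^4\cap C^1_tH^2$ and satisfies $\dot v=X(u)$. Therefore
$$f(t,y)=\langle\xi(t),G(v(t)+y\varphi)\rangle$$
is a polynomial in $y$ with $C^1$ coefficients, and $f(t,\beta_t)\equiv0$.

If $\partial_yf(t,\beta_t)\ne0$ at some time, the implicit function theorem would make $\beta$ differentiable on an interval. So $\partial_yf(t,\beta_t)\equiv0$, which says that $\partial G$ is null. Repeating the argument for higher $y$-derivatives gives $f\equiv0$. In particular $\partial_tf(t,\beta_t)\equiv0$, which says that $[X,G]$ is null.

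We apply the bracket only to constant fields $\psi\in\mathcal S$ and to fields $u\mapsto\mathsf a(x)u$, where $\mathsf a$ is a real $2\times2$ matrix with Schwartz entries. These fields, their brackets with $X$, and all their $\partial$-derivatives are admissible, because $H^2$ is an algebra.

**Step 2: multiplication by $i$ and by $\varphi^2$.**

If $\psi\in\mathcal S$ is null, then so is
$$T_\psi:=\partial^{2\sigma-1}\big(F'(u)\psi\big)=-\partial^{2\sigma-1}[X,\psi].$$
In real coordinates, $F(y_1,y_2)=-\alpha(y_1^2+y_2^2)^\sigma(y_2,-y_1)$. For real $g,h$, differentiation gives
$$T_{g+ih}(u)=c_\sigma\varphi^{2\sigma-1}(gM+hN)u,\qquad c_\sigma=-\alpha(2\sigma)!,$$
where
$$M(y_1,y_2)=(y_2,-(2\sigma+1)y_1),\qquad N(y_1,y_2)=(y_1,-y_2).$$
Apply $\partial$ once more. If $g$ is null, then $i\varphi^{2\sigma}g$ is null. If $ig$ is null, then $\varphi^{2\sigma}g$ is null.

Let $\mathcal R$ be the space of real-valued null Schwartz functions. It contains $\varphi$. For $g\in\mathcal R$ and $j\ge0$, the fields $(\varphi^{2\sigma})^{2j}g$ and $i(\varphi^{2\sigma})^{2j+1}g$ are null. Null constant fields form a closed subspace of $L^2$, and $\varphi\ne0$ almost everywhere. Weierstrass approximation by even and odd polynomials, together with dominated convergence, therefore gives
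$$g\in\mathcal R\quad\Longrightarrow\quad\varphi^2g\in\mathcal R\ \text{ and }\ ig\text{ is null}.\tag{16}$$

**Step 3: gauge rotations.**

Suppose $G(u)=\mathsf au$ is null. Then $\mathsf a\varphi=\partial G$ is null, and so is $T_{\mathsf a\varphi}$. The terms of $[X,G]$ containing $A$ are linear in $u$, so $\partial^{2\sigma}$ annihilates them. By the Leibniz rule,
$$\partial^{2\sigma}[X,G]=c_\sigma\varphi^{2\sigma}(\mathsf aM-M\mathsf a)u-2\sigma T_{\mathsf a\varphi}(u).$$
Hence $\varphi^{2\sigma}(\mathsf aM-M\mathsf a)u$ is null.

For $g\in\mathcal R$, apply this to $G=T_{ig}$. Since $NM-MN=2NM$, the field $\varphi^{4\sigma-1}g\,NMu$ is null. The field $\varphi^{4\sigma-1}g\,Mu$ is also null, being a multiple of $T_{\varphi^{2\sigma}g}$. Multiplication by $i$ is a linear combination of $M$ and $NM$. So the gauge rotation
$$u\mapsto iau,\qquad a=\varphi^{4\sigma-1}g,$$
is null.

By gauge invariance, $F'(u)(iau)=iaF(u)$. Hence $[X,iau]=\Delta(au)-a\Delta u$. Applying $\partial$ gives
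$$g\in\mathcal R\quad\Longrightarrow\quad \mathcal Lg:=\Delta(\varphi^{4\sigma}g)-\varphi^{4\sigma-1}g\,\Delta\varphi\in\mathcal R.\tag{17}$$

**Step 4: the multiplier algebra.**

Let $\mathfrak M$ be the algebra of real Schwartz functions $m$ with $m\mathcal R\subset\mathcal R$. By (16) it contains $s=\varphi^2$. For $m,n\in\mathfrak M$ and $g\in\mathcal R$,
$$\mathcal L(mng)-m\mathcal L(ng)-n\mathcal L(mg)+mn\mathcal Lg=2s^{2\sigma}\Gamma(m,n)\,g.$$
By (17), it follows that $s^{2\sigma}\Gamma(m,n)\in\mathfrak M$.

Let $\mathfrak M'$ be the algebra of real Schwartz functions $m$ such that $s^jm\in\mathfrak M$ for some $j\ge1$. We have just shown that $\Gamma(\mathfrak M,\mathfrak M)\subset\mathfrak M'$. The identity
$$s^j\Gamma(m,n)=\Gamma(s^jm,n)-js^{j-1}m\,\Gamma(s,n)$$
gives first $\Gamma(\mathfrak M',\mathfrak M)\subset\mathfrak M'$, and then $\Gamma(\mathfrak M',\mathfrak M')\subset\mathfrak M'$. So $\mathfrak M'$ contains the algebra $\mathfrak A$ of Lemma 13.

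**Step 5: density.**

By Lemma 13, and because $s\in\mathfrak M$ does not vanish on $\Omega$, the algebra $\mathfrak M$ separates the points of $\Omega$.

Let $\mathfrak M_0$ be the ideal of functions in $\mathfrak M$ that vanish outside $\Omega$. For $m_1,\dots,m_d\in\mathfrak A$ and large $j$, it contains $s^j\det(\Gamma(m_k,m_l))_{k,l}$. So $\mathfrak M_0$ has no common zero in $\Omega$. Being an ideal, it then also separates the points of $\Omega$. By Stone–Weierstrass it is dense in $C_0(\Omega;\mathbb R)$.

For $m\in\mathfrak M_0$, both $m\varphi$ and $im\varphi$ are null. Thus $\int m\varphi\,\xi_1\,dx=0$. Since $\varphi\xi_1\in L^1$, it vanishes almost everywhere on $\Omega$. Hence $\xi_1=0$. ∎

Brownian paths are almost surely nowhere differentiable. By Lemma 12, Proposition 14 and Lemma 10, every solution starting in $\Sigma\cap H^4$ is almost surely correctable. This is condition (a). Condition (b) was proved in §7.1, and (R) holds because $\varphi\in\mathcal S$. Propositions 11 and 8 prove Theorem C. ∎
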